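\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Generalized Prym varieties and the uniformization of $\A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

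\begin{abstract}
Let a finite group $G$ act on a complex curve $X$. Each irreducible rational representation of $G$ determines an isogeny factor of the Jacobian of $X$, called a generalized Prym variety. By work of Wirtinger and of Alexeev, Donagi, Farkas, Izadi and Ortega, the general principally polarized abelian variety of dimension at most six arises in this way. We show that this fails in every sufficiently large dimension, for all groups and all covers. More precisely, there is an absolute constant $C$ such that a generalized Prym variety of dimension $g$ depends on at most $2g+C$ moduli, unless it is isogenous to a Jacobian or to the Prym variety of a double cover.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:Intro}

Suppose that $X$ is a smooth connected projective curve and that $G$ is a finite group of automorphisms of $X$. For a rational representation $V$ of $G$, the space $\Hom_G(V,H^1(X,\Q))$ is a polarizable Hodge structure of weight one. It therefore determines an abelian variety $P_G(X,V)$, up to isogeny. If $V$ is irreducible over $\Q$, then $P_G(X,V)$ is called a \emph{generalized Prym variety}. The Jacobian of $X$ is isogenous to a product of powers of these varieties \cite{Donagi1993,LangeRecillas2004}. The trivial representation gives the Jacobian of $X/G$, and a character of order two gives the classical Prym variety of a double cover, which may be ramified.

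The construction depends only on the curve $X/G$, the branch points, and discrete monodromy data. It thus gives families of abelian varieties over Hurwitz spaces, and in low dimension these families \emph{uniformize} the moduli space $\A_g$ of principally polarized abelian varieties, in the sense that they contain its general member. For $g\le3$ one uses Jacobians. For $g\le5$ one uses Prym varieties of \'etale double covers, by a theorem of Wirtinger (see \cite{Beauville1977}). Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO2020} treated $g=6$ using a construction of Kanev \cite{Kanev1995}: here $G$ is the Weyl group of $E_6$, $V$ is its reflection representation, and $X\to\P^1$ has $24$ branch points. Many further constructions of this kind are known \cite{CLRR2009}, but none of the known ones uniformizes $\A_g$ for any $g\ge7$.

Is there, for every $g$, some group and some cover that uniformize $\A_g$? A count of parameters does not answer this. For fixed $g$ there are infinitely many possible groups, and the number of branch points is unbounded.

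In this paper we give a negative answer for all sufficiently large $g$. For a complex abelian variety $A$, define its \emph{number of moduli} $\mu(A)$ to be the least transcendence degree over $\Q$ of a field over which $A$ is defined. This is an isogeny invariant. We prove:

\begin{thm}\label{thm:Main}
There is an absolute constant $C$ such that every generalized Prym variety $P$ of dimension $g$ satisfies at least one of the following:
\begin{enumerate}
\item $P$ is isogenous to the Jacobian of a curve,
\item $P$ is isogenous to the Prym variety of a double cover of curves,
\item $\mu(P)\le 2g+C$.
\end{enumerate}
\end{thm}

No assumption is made on the group, the representation, the genus of $X/G$, or the ramification. Informally, the theorem says:

\medskip

\noindent\textit{In large dimension, the two classical constructions have far more moduli than any of their generalizations.}

\medskip

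The proof uses the classification of finite simple groups. We do not compute $C$, so the uniformization question remains open for finitely many $g\ge7$.

\subsection{Consequences for uniformization.}
A Jacobian of dimension $g\ge2$ has at most $3g-3$ moduli. A double cover of a curve of genus $h$ with $n$ branch points has a Prym variety of dimension $g=h-1+n/2$, and $3h-3+n\le 3g$. The Prym map for \'etale double covers is generically finite when $g\ge5$ \cite{Beauville1977,FriedmanSmith1982}, so the value $3g$ is attained. On the other hand, a very general member of $\A_g$ has $g(g+1)/2$ moduli. Theorem \ref{thm:Main} therefore gives:

\begin{cor}\label{cor:Main}
There is an integer $g_0$ such that for all $g\ge g_0$:
\begin{enumerate}
\item The largest number of moduli of a generalized Prym variety of dimension $g$ is exactly $3g$.
\item A very general principally polarized abelian variety of dimension $g$ is not isogenous to any generalized Prym variety.
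\end{enumerate}
\end{cor}

This also covers constructions that start from a non-Galois cover $Z\to Y$ and a correspondence supported on $Z\times_YZ$, as those of \cite{Kanev1995,CLRR2009,ADFIO2020} do. Write $Z=X/H$, where $X\to Y$ is the Galois closure. The endomorphism of $\Jac(Z)=P_G(X,\Q[G/H])$ defined by the correspondence comes from $\End_G(\Q[G/H])$, so its image is isogenous to a product of generalized Prym varieties. A very general member of $\A_g$ is simple. Hence for $g\ge g_0$ no Prym--Tyurin map of this type, defined on any Hurwitz space, dominates $\A_g$. Every principally polarized abelian variety is a Prym--Tyurin variety of some exponent \cite[Chapter 12]{BirkenhakeLange2004}; we conclude that the correspondences involved cannot in general come from a cover.

The bound applies to other large families too. Schoen \cite{Schoen1988} used Prym varieties of cyclic covers to prove cases of the Hodge conjecture for abelian varieties of Weil type. A very general member of a maximal family of $2m$-dimensional abelian varieties of Weil type has $m^2$ moduli, so for large $m$ it is not a generalized Prym variety for any group.

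\subsection{Related work.}
De Gaay Fortman and Schreieder \cite{dGFS} showed that no power of a very general member of $\A_g$, $g\ge4$, is isogenous to a Jacobian. In our setting the Jacobian of $X$ may have many factors besides $P$, and we use a different method.

Our method belongs to the study of monodromy groups of covers of small genus, developed by Guralnick and Thompson \cite{GuralnickThompson1990} and, for alternating groups, by Guralnick and Shareshian \cite{GuralnickShareshian2007}. From that work we take two ideas: to combine the Riemann--Hurwitz formula with bounds on fixed points, and to compare an action of an alternating group with its natural action. Here they are applied to arbitrary linear representations of arbitrary finite groups. The character estimates that we need are due to Gluck \cite{Gluck1993} and to M\"uller and Schlage-Puchta \cite{MSP2007}.

\subsection{Alternating components and the proof of Theorem \ref{thm:Main}.}
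The main case is that of a cover of $\P^1$ and a representation that is not induced. Let $\sigma_1,\ldots,\sigma_n$ be the local monodromies. The dimension of $P$ determines the sum of the ranks of the operators $\sigma_i-1$. So $n$ can be much larger than $2g$ only if many $\sigma_i$ fix almost all of $V$. This forces $G$ to have a subnormal subgroup $A_N$ with $N$ large.

Such a subgroup gives a transitive permutation action of $G$, hence an intermediate curve. The genus of that curve is non-negative, and this fact accounts for nearly all of the available rank. We show that the small remainder bounds $n$, except when the representation is the tensor product of the standard representation of $A_N$ with one that has no large alternating component. In that case $n$ can indeed be unbounded. But then $P$ can be recovered from the second tensor factor on the intermediate curve, and there the number of parameters is small.

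\subsection{Organization} Section \ref{sec:Prym} collects the formal properties of generalized Prym varieties, and Section \ref{sec:Fixed} gives the estimates on fixed spaces and characters. The main new step is the count of branch points in Section \ref{sec:Count}. Theorem \ref{thm:Main} is deduced in Section \ref{sec:Proof}.

\subsection{Conventions}
Curves are complex, smooth, connected and projective. Complex representations of finite groups are given invariant Hermitian forms. We write $[x,y]=xyx^{-1}y^{-1}$.

\section{Generalized Prym varieties}\label{sec:Prym}

\subsection{Formal properties and dimension.}
The variety $P_G(X,V)$ is additive in $V$. If $K$ is a normal subgroup acting trivially on $V$, then $P_G(X,V)=P_{G/K}(X/K,V)$. If $V_1$ is a representation of a subgroup $H$, then Frobenius reciprocity gives
\begin{align}\label{eq:Frobenius}
P_G(X,\Ind_H^GV_1)=P_H(X,V_1).
\end{align}
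In particular, if a subgroup $H_0$ has a nonzero fixed vector in an irreducible $V$, then $P_G(X,V)$ is an isogeny factor of $\Jac(X/H_0)$.

Suppose $X/G$ has genus $h$, and $X\to X/G$ has $n$ branch points, with local monodromies $\sigma_1,\ldots,\sigma_n\in G\smallsetminus\{1\}$. For a complex representation $E$ of $G$ and $\sigma\in G$, set $\rho_E(\sigma)=\rank(\sigma-1\mid E)$. The Riemann--Hurwitz formula with coefficients in $E$ reads
\begin{align}\label{eq:Euler}
\dim\Hom_G(E,H^1(X,\C))=(2h-2)\dim E+\sum_{i=1}^n\rho_E(\sigma_i)+2\dim E^G.
\end{align}
We denote this number by $b(E)$. If $V$ is irreducible over $\Q$, then $V\otimes\C$ is a sum of Galois conjugates of one irreducible representation $E$, say $d$ of them counted with multiplicity. Thus $g=\dim P_G(X,V)$ satisfies $2g=d\cdot b(E)$, and
\begin{align}\label{eq:bg}
b(E)\le 2g,\qquad\text{with } b(E)\le g\text{ if the character of $E$ is not real}.
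\end{align}

\subsection{Counting moduli.}

\begin{lem}\label{lem:Moduli}
Let $Z\to Y$ be a cover with $n$ branch points, where $Y$ has genus $h$. Every isogeny factor $A$ of $\Jac(Z)$ has $\mu(A)\le 3h+n$. If $2h-2+n>0$, then $\mu(A)\le 3h-3+n$.
\end{lem}
\begin{proof}
The curve $Y$ and the branch points are defined over an algebraically closed field $k\subset\C$ whose transcendence degree satisfies the stated bounds. Finite \'etale covers of the punctured curve descend to $k$, so $Z$ and its Jacobian do. Abelian subvarieties and finite subgroups of an abelian variety over $k$ also descend to $k$. Hence $A$ is defined over $k$.
\end{proof}

\subsection{Reduced pairs.}

\begin{Def}
A \emph{reduced pair} $(G,E)$ is a finite group $G$ with a faithful irreducible complex representation $E$ such that, for every normal subgroup $K$ of $G$, the irreducible constituents of $E|_K$ are Galois conjugate to one another.
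\end{Def}

Galois conjugate representations have the same kernel. So in a reduced pair every irreducible constituent of $E|_K$ is faithful.

\begin{lem}\label{lem:Reduced}
Every generalized Prym variety can be written as $P_G(X,V)$, with $V$ irreducible over $\Q$, in such a way that $(G,E)$ is reduced for an irreducible constituent $E$ of $V\otimes\C$.
\end{lem}
\begin{proof}
Choose a presentation with $\abs{G}$ minimal. Then $V$ is faithful, and so is $E$. Let $K$ be normal in $G$. If $V|_K$ were not isotypic over $\Q$, then by Clifford's theorem $V$ would be induced from an irreducible rational representation of a proper subgroup. By \eqref{eq:Frobenius} this contradicts minimality. So $V|_K$ is a multiple of one irreducible rational representation, whose complex constituents are Galois conjugate.
\end{proof}

\section{Fixed spaces and character ratios}\label{sec:Fixed}

For a unitary operator $\sigma$ on a space $E$ of dimension $r$, set
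\[
f_E(\sigma)=\frac{\rank(\sigma-1)}{r},\qquad \nu_E(\sigma)=\min_{\abs{z}=1}f_E(z\sigma),\qquad t_E(\sigma)=\frac{\abs{\tr\sigma}}{r}.
\]
We drop the subscript when $E$ is the representation in the reduced pair under discussion. The function $f$ is subadditive, and invariant under conjugation and inversion. Scalars do not affect commutators. Hence
\begin{align}\label{eq:Basic}
f([\sigma,\tau])\le 2\nu(\sigma)\le 2f(\sigma),\qquad\qquad t(\sigma)\ge\frac{\operatorname{Re}\tr\sigma}{r}\ge 1-2f(\sigma).
\end{align}

\subsection{Results from character theory.}
We use the following three results. Write $S^\lambda$ for the irreducible representation of $S_N$ attached to a partition $\lambda$, and $\chi_\lambda$ for its character.

\begin{thm}[Gluck, \cite{Gluck1993}]\label{thm:Gluck}
There is an absolute constant $\gamma<1$ such that $\abs{\chi(y)}\le\gamma\chi(1)$ whenever $L$ is a finite quasisimple group of Lie type, $\chi$ is a nontrivial irreducible character of $L$, and $y\in L$ is not central.
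\end{thm}

\begin{thm}[M\"uller and Schlage-Puchta, \cite{MSP2007}]\label{thm:MSP}
There is an absolute constant $a>0$ with the following property for all large $N$. Let $s\in S_N$, and let $F$ be the maximum of $1$ and the number of fixed points of $s$. Then for every $\lambda$,
\[
\abs{\chi_\lambda(s)}\le\chi_\lambda(1)^{\,1-a\log(N/F)/\log N}.
\]
\end{thm}

\begin{thm}[Rasala, \cite{Rasala1977}]\label{thm:Rasala}
Fix $K$, and let $N$ be large. If $\dim S^\lambda<N^K$, then $\lambda$ or its transpose has first row of length at least $N-K$. If $\dim S^\lambda\notin\{1,N-1\}$, then $\dim S^\lambda\ge N(N-3)/2$.
\end{thm}

\subsection{Elements with large fixed spaces.}
Recall that a \emph{component} of $G$ is a quasisimple subnormal subgroup. Distinct components commute. An element that centralizes the Fitting subgroup and all the components lies in the Fitting subgroup \cite[Section 31]{Aschbacher2000}.

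Let $(G,E)$ be reduced and let $L$ be a component. The conjugates of $L$ generate a normal subgroup, which is their central product. It follows that the irreducible constituents of $E|_L$ are faithful and Galois conjugate. In particular, for $y\in L$, the number $f(y)$ can be computed on any one of them.

\begin{Def}
An \emph{alternating component of degree $N$} of $(G,E)$ is a component $L\cong A_N$, with $N\ge7$, such that the irreducible constituents of $E|_L$ extend to $S_N$. Let $N(G,E)$ be the largest degree of an alternating component, or $1$ if there is none.
\end{Def}

The next estimate is of a familiar type; compare \cite{Gordeev1991,GuralnickTiep2012}. We include a proof of the form that we need.

\begin{prop}\label{prop:Gap}
There is an absolute constant $c\in(0,1/2]$ such that, for every reduced pair $(G,E)$ and every $\sigma\in G\smallsetminus\{1\}$,
\[
f(\sigma)\ge \frac{c}{N(G,E)}.
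\]
If $\sigma$ is not a scalar, then $\nu(\sigma)\ge c/(2N(G,E))$.
\end{prop}

\begin{proof}
A nonscalar element is not central, so the second statement follows from the first and \eqref{eq:Basic}. We prove the first in three steps.

\emph{Step 1: the Fitting subgroup $F$.} We claim that $f(y)\ge1/2$ for $y\in F\smallsetminus\{1\}$. Let $A$ be maximal among abelian normal subgroups of $G$; it lies in $F$. The constituents of $E|_A$ are faithful characters, so $f=1$ on $A\smallsetminus\{1\}$. By \eqref{eq:Basic}, it is enough to show that each $y\in F\smallsetminus A$ has a commutator in $A\smallsetminus\{1\}$. This is clear if $y$ does not centralize $A$.

Otherwise $y$ lies in the nilpotent normal subgroup $F_1=C_F(A)$. By maximality, every abelian normal subgroup of $G$ contained in $F_1$ lies in $A$. In particular $Z(F_1)=A$. If $F_1$ had nilpotency class $d\ge3$, the $(d-1)$-th term of its lower central series would be abelian, hence central, which is absurd. So $[F_1,F_1]\subseteq A$. Since $y\notin Z(F_1)$, the claim follows.

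Consequently $f(\sigma)\ge1/4$ if $\sigma$ lies in $F$ or fails to centralize $F$. We may therefore assume that $\sigma$ fails to centralize some component $L$.

\emph{Step 2: $\sigma$ does not normalize $L$.} For $x,z\in L$ we have $[[\sigma,x^{-1}],z]=[x,z]$, so $f([x,z])\le4f(\sigma)$. Let $\chi$ be the character of a constituent of $E|_L$. The mean of $\chi([x,z])/\chi(1)$ over $L\times L$ is $\chi(1)^{-2}\le1/4$. So $f([x,z])\ge3/8$ for some $x,z$, and $f(\sigma)\ge3/32$.

\emph{Step 3: $\sigma$ normalizes $L$.} Since $L$ is perfect, some $y=[\sigma,x]$ with $x\in L$ is a noncentral element of $L$. It suffices to bound $f(y)$ from below. If $L$ is of Lie type, use Theorem \ref{thm:Gluck} and \eqref{eq:Basic}. Any finite list of groups $L$ can be absorbed into $c$. By the classification of finite simple groups, we are left with $L=A_N$ or its double cover, for $N\ge8$.

Choose a $3$-cycle that does not commute with the image of $y$ in $A_N$, and let $y'$ be the commutator of $y$ with a lift of it. The image of $y'$ is nontrivial and moves at most six points. So $y'$ is a noncentral element of the preimage $L_8\subseteq L$ of a natural subgroup $A_8$. The group $L_8$ is quasisimple of order at most $8!$, so each $w\in L_8$ is a product of at most $8!$ conjugates of $y'$. Thus $f(w)\le 2\cdot 8!\cdot f(y)$, and it remains to choose $w$.

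If $L$ is the double cover, take the central involution, which has $f(w)=1$. If $L=A_N$, take a $3$-cycle. Fewer than $N$ three-cycles generate $L$, and $E^L=0$, so $f(w)\ge1/N$. This is enough if $L$ is an alternating component. If it is not, a constituent of $E|_L$ is one half of $S^\lambda$ for a self-conjugate $\lambda$, and its normalized character at $w$ equals that of $S^\lambda$. The contents $c(\square)$ of the boxes of $\lambda$ have absolute value at most $(N-1)/2$. By Frobenius's formula,
\[
\frac{\chi_\lambda(w)}{\chi_\lambda(1)}=\frac{3\sum_{\square}c(\square)^2-3\binom N2}{N(N-1)(N-2)}\le\frac{3(N-1)}{4(N-2)}\le\frac78 .
\]
So $f(w)\ge1/16$ by \eqref{eq:Basic}.
\end{proof}

\subsection{Comparison with the natural action of $S_N$.}
For $s\in S_N$, let $p(s)$ be the proportion of points fixed by $s$, and let $t_\lambda(s)=\abs{\chi_\lambda(s)}/\chi_\lambda(1)$.

\begin{lem}\label{lem:Characters}
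There are absolute constants $\delta\in(0,1/2)$, $C_0\ge2$ and $N_1$ such that the following hold for $N\ge N_1$, $\dim S^\lambda>1$ and $s\in S_N$.
\begin{enumerate}
\item $t_\lambda(s)\le p(s)+C_0/N$.\label{it:Char1}
\item If $1-p(s)\le\delta$, then $t_\lambda(s)\le p(s)$.\label{it:Char2}
\item If $1-p(s)\le\delta$, $s\ne1$ and $\dim S^\lambda>N-1$, then $t_\lambda(s)\le p(s)-1/N$.\label{it:Char3}
\end{enumerate}
\end{lem}

\begin{proof}
Write $p=p(s)$ and $x=1-p$. If $\dim S^\lambda=N-1$, then $t_\lambda(s)=\abs{Np-1}/(N-1)$, which gives (\ref{it:Char1}) and (\ref{it:Char2}). In the other cases we prove (\ref{it:Char1}) together with
\begin{align}\label{eq:ThreeHalves}
t_\lambda(s)\le 1-\tfrac32x\qquad\text{for }x\le\delta.
\end{align}
This implies (\ref{it:Char2}) and (\ref{it:Char3}), since $x\ge2/N$ when $s\neq1$.

Fix an integer $K\ge2/a$. If $\dim S^\lambda\ge N^K$, then Theorem \ref{thm:MSP} gives $t_\lambda(s)\le\max(p,1/N)^2$, and both claims follow. Transposing $\lambda$ does not change $t_\lambda$. So by Theorem \ref{thm:Rasala} we may assume $\lambda=(N-k,\kappa)$, where $\kappa$ is a partition of $k$ and $2\le k\le K$. Implied constants below depend only on $K$.

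By Pieri's rule,
\[
I:=\Ind_{S_{N-k}\times S_k}^{S_N}(1\otimes S^\kappa)=S^\lambda\oplus R,
\]
where $R$ is a sum of boundedly many irreducibles, each with first row longer than $N-k$. Each of these occurs in the permutation representation on $\{1,\ldots,N\}^{k-1}$. The quantity $\chi(1)-\chi(s)$ is additive and non-negative on characters of $S_N$. With $D=\dim I\ge\binom Nk$, it follows that
\[
\dim R=O(D/N),\qquad 0\le\dim R-\chi_R(s)=O(Dx/N).
\]
Also $\abs{\chi_I(s)}\le qD$, where $q$ is the proportion of $k$-element subsets that are invariant under $s$. An invariant subset either consists of fixed points or contains a pair $\{i,s(i)\}$ with $s(i)\neq i$. So $q\le p^k+O(1/N)$, which proves (\ref{it:Char1}).

A subset containing exactly one moved point is not invariant. Hence $1-q\ge kx(1-2x)^{k-1}\ge\frac74x$ for $N$ large and $x\le\delta$, if $\delta$ is small. Therefore
\[
\chi_\lambda(1)-\chi_\lambda(s)\ge\left(\tfrac74-O(1/N)\right)Dx\ge\tfrac32\,x\,\chi_\lambda(1).
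\]
Finally, $S^\lambda$ occurs in the permutation representation on $\{1,\ldots,N\}^k$, so $\chi_\lambda(1)-\chi_\lambda(s)=O(x\chi_\lambda(1))$. After decreasing $\delta$ we have $\chi_\lambda(s)\ge0$, and \eqref{eq:ThreeHalves} follows.
\end{proof}

We enlarge $N_1$ so that $N_1\ge\max(10,4C_0/\delta)$, and so that the second assertion of Theorem \ref{thm:Rasala} holds for $N\ge N_1$.

\section{Covers of the line with a large alternating component}\label{sec:Count}

Throughout this section $(G,E)$ is a reduced pair of dimension $r\ge2$, and $X\to X/G=\P^1$ has local monodromies $\sigma_1,\ldots,\sigma_n$. We set $b=b(E)$. Formula \eqref{eq:Euler} becomes
\begin{align}\label{eq:Budget}
\sum_{i=1}^n\rho_E(\sigma_i)=b+2r,\qquad\text{or equivalently}\qquad \sum_{i=1}^nf(\sigma_i)=2+\frac br .
\end{align}
For a function $\varphi$ on $G$, we write $\bar\varphi(\sigma)$ for its mean over the cyclic group generated by $\sigma$.

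\subsection{The excess of a branch point.}\label{sec:Excess}
Let $L$ be an alternating component of degree $N\ge N_1$. Let $L_1,\ldots,L_k$ be its conjugates and $M=L_1\times\cdots\times L_k$. Through $\Aut(M)=S_N\wr S_k$, the group $G$ acts transitively on a set $\Omega=\Omega_1\sqcup\cdots\sqcup\Omega_k$ with $\abs{\Omega_j}=N$. Let $p(\sigma)$ be the proportion of points of $\Omega$ fixed by $\sigma$.

An irreducible constituent of $E|_M$ has the form $W=W_1\otimes\cdots\otimes W_k$, where each $W_j$ is nontrivial and extends to $S_N$. Its character is rational, so $E|_M$ is a multiple of $W$. By Clifford theory we have
\[
E=W\otimes U,\qquad U=\Hom_M(W,E),
\]
and each $\sigma\in G$ acts as $\sigma_W\otimes\sigma_U$, with unitary factors determined up to scalars. Thus $t=t_W\,t_U\le t_W$.

\begin{Def}
An element $\sigma\in G$ is \emph{$L$-small} if it preserves each $\Omega_j$ and moves at most $\delta N$ points of each. The component $L$ is \emph{standard} if $k=1$ and $\dim W=N-1$. The \emph{excess} of $\sigma$ is
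\[
e_L(\sigma)=f(\sigma)-\bigl(1-\bar p(\sigma)\bigr).
\]
\end{Def}

Powers of an $L$-small element are $L$-small. The number $1-f(\sigma)$ is the mean of the normalized trace over the powers of $\sigma$, so
\begin{align}\label{eq:ExcessLower}
e_L(\sigma)\ge\bar p(\sigma)-\bar t(\sigma).
\end{align}

\begin{lem}\label{lem:Pointwise}
Let $\sigma\in G$.
\begin{enumerate}
\item We have $e_L(\sigma)\ge-C_0/N$.\label{it:Point1}
\item If $\sigma$ is not $L$-small, then $f(\sigma)\ge\delta/4$.\label{it:Point2}
\item If $\sigma$ is $L$-small, then $t_W(\sigma)\le p(\sigma)$ and $e_L(\sigma)\ge0$.\label{it:Point3}
\item If $\sigma$ is $L$-small and acts nontrivially on $\Omega$, and $L$ is not standard, then $e_L(\sigma)\ge1/(2N)$.\label{it:Point4}
\end{enumerate}
\end{lem}

\begin{proof}
Suppose $\sigma$ permutes the $L_j$ nontrivially. Then $\sigma_W$ is a permutation of the tensor factors composed with a tensor product of unitary maps. Its trace is a product of traces on spaces of dimension $\dim W_1$, one for each cycle of the permutation. So $t_W(\sigma)\le1/\dim W_1\le1/(N-1)$.

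Otherwise $\sigma$ induces permutations $s_j$ of the $\Omega_j$, and $t_W(\sigma)=\prod_jt_{\lambda_j}(s_j)$, where $S^{\lambda_j}$ extends $W_j$. By Lemma \ref{lem:Characters}, $t_W(\sigma)\le\min_jp(s_j)+C_0/N$.

In both cases $t_W\le p+C_0/N$, so (\ref{it:Point1}) follows from \eqref{eq:ExcessLower}. If $\sigma$ is not $L$-small, the same estimates give $t(\sigma)\le1-\delta/2$, and (\ref{it:Point2}) follows from \eqref{eq:Basic}. If $\sigma$ is $L$-small, then $t_W(\sigma)\le\prod_jp(s_j)\le p(\sigma)$, and the same is true of its powers. This proves (\ref{it:Point3}).

Under the hypotheses of (\ref{it:Point4}) we claim that $t_W(\sigma)\le p(\sigma)-1/N$. For $k=1$ this is part (\ref{it:Char3}) of Lemma \ref{lem:Characters}. For $k\ge2$, let $x_1\ge x_2$ be the two largest of the numbers $1-p(s_j)$. Then $2/N\le x_1\le1/2$, and
\[
p(\sigma)-t_W(\sigma)\ge1-\frac{x_1+x_2}2-(1-x_1)(1-x_2)\ge\frac{x_1}2\ge\frac1N .
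\]
At least half of the powers of $\sigma$ act nontrivially on $\Omega$, and the claim applies to each of these. The others satisfy $t\le p$. Now use \eqref{eq:ExcessLower}.
\end{proof}

\begin{prop}\label{prop:Excess}
At most $(4/\delta)(2+b/r)$ of the $\sigma_i$ fail to be $L$-small. Moreover, with $C_1=2+8C_0/\delta$,
\[
\sum_{\sigma_i\ L\text{-small}}e_L(\sigma_i)\le\frac{2b}r+\frac{C_1}N .
\]
\end{prop}

\begin{proof}
The first statement follows from \eqref{eq:Budget} and part (\ref{it:Point2}) of Lemma \ref{lem:Pointwise}. The number of cycles of $\sigma$ on $\Omega$ is $\abs{\Omega}\bar p(\sigma)$. The transitive $G$-set $\Omega$ defines a connected cover of $\P^1$, and the Riemann--Hurwitz formula for it gives
\[
\sum_{i=1}^n\bigl(1-\bar p(\sigma_i)\bigr)\ge2-\frac2{\abs{\Omega}}\ge2-\frac2N .
\]
Subtracting this from \eqref{eq:Budget}, we get $\sum_ie_L(\sigma_i)\le b/r+2/N$. By part (\ref{it:Point1}) of Lemma \ref{lem:Pointwise}, discarding the terms that are not $L$-small increases the sum by at most $\frac{4C_0}{\delta N}(2+b/r)$. Since $N\ge4C_0/\delta$, the result follows.
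\end{proof}

\begin{cor}\label{cor:Nonstandard}
There is an absolute constant $C_2$ such that, if $L$ is not standard and $N=N(G,E)$, then $n\le C_2(1+b/N)$.
\end{cor}

\begin{proof}
Every $L$-small $\sigma_i$ has excess at least $c/N$. If it acts nontrivially on $\Omega$, this is part (\ref{it:Point4}) of Lemma \ref{lem:Pointwise}. Otherwise $e_L(\sigma_i)=f(\sigma_i)$, and Proposition \ref{prop:Gap} applies. So by Proposition \ref{prop:Excess},
\[
n\le\frac4\delta\left(2+\frac br\right)+\frac1c\left(\frac{2bN}r+C_1\right).
\]
Since $L$ is not standard, $r\ge\dim W\ge N(N-3)/2$.
\end{proof}

\subsection{Standard components and the intermediate curve.}\label{sec:Standard}
Now suppose that $L$ is standard. Then $W$ extends to the representation $\C[\Omega]/\C$ of $G$, which is defined over $\Q$. With this choice $U$ is an irreducible representation of $G$, trivial on $L$. Set $u=\dim U$, so that $r=(N-1)u$, and let $G_U$ be the image of $G$ in $\GL(U)$.

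\begin{lem}\label{lem:UReduced}
The pair $(G_U,U)$ is reduced. Its alternating components are the isomorphic images of the alternating components of $(G,E)$ other than $L$.
\end{lem}

\begin{proof}
Let $K\supseteq L$ be the preimage in $G$ of a normal subgroup of $G_U$. For each irreducible constituent $U'$ of $U|_K$, the representation $W\otimes U'$ is an irreducible constituent of $E|_K$, because $W|_L$ is irreducible. We recover $U'$ from it as $\Hom_L(W,W\otimes U')$. Since $W$ is defined over $\Q$, the $U'$ are Galois conjugate.

The centralizer $C_G(L)$ acts trivially on $W$, hence faithfully on $U$. The subgroup $L\times C_G(L)$ has index at most two in $G$, so $C_G(L)$ has index at most two in $G_U$. The components of $G_U$ are therefore those of $C_G(L)$, which are the components of $G$ other than $L$. Each has the same constituents in $U$ as in $E$.
\end{proof}

Let $H\subset G$ be the stabilizer of a point of $\Omega$, and let $H_0$ be the kernel of its action on $U$. Since $G=LH$, we have $H/H_0=G_U$. The group $H$ has a nonzero fixed vector in $W$, so $E^{H_0}\neq0$. Let $h'$ be the genus of $X/H$, and let $\tau_1,\ldots,\tau_{n'}\in G_U\smallsetminus\{1\}$ be the local monodromies of the Galois cover $X/H_0\to X/H$.

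\begin{lem}\label{lem:Transfer}
With this notation:
\begin{enumerate}
\item $\rho_E(\sigma)\ge(N/2-1)\,\rho_U(\sigma)$ for all $\sigma\in G$.\label{it:Trans1}
\item $2h'u+\sum_{j=1}^{n'}\rho_U(\tau_j)=b+\sum_{i=1}^n\rho_U(\sigma_i)$.\label{it:Trans2}
\item If $u\ge2$ and $n>b$, then $2h'+\sum_{j=1}^{n'}f_U(\tau_j)\le b/u+9$.\label{it:Trans3}
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Ind_H^G(U|_H)=\C[\Omega]\otimes U=E\oplus U$. A cycle of $\sigma$ on $\Omega$ of length $\ell$ contributes $(\ell-1)u+\rho_U(\sigma^\ell)$ to the rank of $\sigma-1$ on this space. This contribution is at least $\ell\rho_U(\sigma)/2$. Summing over cycles gives (\ref{it:Trans1}). For (\ref{it:Trans2}), apply \eqref{eq:Euler} to $(H,U)$ and to $(G,E\oplus U)$, and compare them by Frobenius reciprocity.

Suppose $u\ge2$. Every $\sigma\neq1$ has $\rho_E(\sigma)\ge2$: if $\sigma_U\ne1$ this follows from (\ref{it:Trans1}), and otherwise $\rho_E(\sigma)$ is a positive multiple of $u$. So $2n\le b+2r$. If $n>b$, then $b<2r$, and by (\ref{it:Trans1}),
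\[
\sum_i\rho_U(\sigma_i)\le\frac{b+2r}{N/2-1}\le\frac{8(N-1)u}{N-2}\le9u .
\]
Now (\ref{it:Trans3}) follows from (\ref{it:Trans2}).
\end{proof}

\subsection{Two large components.}
If $U$ has a large alternating component of its own, the numbers $f_U(\tau_j)$ may be small, and Lemma \ref{lem:Transfer} does not give a good bound on $n'$. In that case we bound $n$ directly, by playing the two components against each other.

\begin{prop}\label{prop:Two}
There is an absolute constant $C_3$ with the following property. Suppose that $L$ is standard, $N=N(G,E)$, $N':=N(G_U,U)\ge N_1$, and $n>b$. Then $n\le C_3(1+b/u)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:UReduced}, $(G,E)$ has an alternating component $L'\neq L$ of degree $N'$. In particular $N'\le N$ and $u\ge N'-1\ge2$.

We first bound $N/N'$. The group $G_U$ contains $A_{N'}$ and acts faithfully on the curve $X_U=X/\ker(G\to G_U)$, which therefore has genus at least two. Hurwitz's bound gives $2g(X_U)-2\ge\abs{G_U}/42$. The map $X/H_0\to X_U$ has degree $N$, so
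\[
\abs{G_U}(2h'-2+n')\ge 2g(X/H_0)-2\ge N\bigl(2g(X_U)-2\bigr)\ge\frac{N\abs{G_U}}{42}.
\]
Thus $2h'+n'\ge N/42$. On the other hand, $f_U(\tau_j)\ge c/N'$ by Proposition \ref{prop:Gap}. Part (\ref{it:Trans3}) of Lemma \ref{lem:Transfer} now yields
\begin{align}\label{eq:Ratio}
\frac N{N'}\le\frac{42}c\left(\frac bu+9\right).
\end{align}

Next we count the branch points in three groups. By Proposition \ref{prop:Excess}, at most $(4/\delta)(2+b/r)$ of the $\sigma_i$ are not $L$-small.

Suppose $\sigma=\sigma_i$ is $L$-small and $\sigma_U$ is not a scalar. Let $m_z$ be the proportion of eigenvalues of $\sigma_U$ equal to $z$. The mean of $t_U^2$ over the powers of $\sigma$ is $\sum_zm_z^2\le\max_zm_z=1-\nu_U(\sigma)$. Hence $\bar t_U(\sigma)\le1-\nu_U(\sigma)/2$. On the powers of $\sigma$ we have $t\le p\,t_U$ and $p\ge1/2$. So \eqref{eq:ExcessLower} and Proposition \ref{prop:Gap} give
\[
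e_L(\sigma)\ge\frac{1-\bar t_U(\sigma)}2\ge\frac{\nu_U(\sigma)}4\ge\frac c{8N}.
\]
By Proposition \ref{prop:Excess}, there are at most $(8/c)(2bN/r+C_1)$ such branch points.

Finally, suppose $\sigma_U$ is a scalar. Then $\sigma$ commutes with all conjugates of $L'$, since these act trivially on $W$. So $\sigma$ is $L'$-small and $e_{L'}(\sigma)=f(\sigma)\ge c/N$. Proposition \ref{prop:Excess}, applied to $L'$, shows that there are at most $(1/c)(2bN/r+C_1N/N')$ such branch points.

Add the three bounds, and use \eqref{eq:Ratio} together with $N/r\le2/u$.
\end{proof}

\section{The number of moduli of a generalized Prym variety}\label{sec:Proof}

Fix an integer $N_0\ge\max(N_1,C_2,C_3+1)$, and set $c_0=c/N_0$. These are absolute constants. We prove the following more precise form of the main result.

\begin{thm}\label{thm:Precise}
There is an absolute constant $C$ with the following property. Let $P$ be a generalized Prym variety of dimension $g$ that is isogenous neither to a Jacobian nor to the Prym variety of a double cover. Then $P$ is an isogeny factor of the Jacobian of a Galois cover of a curve of genus $h_*$, branched at $n_*$ points, with $3h_*+n_*\le2g+C$.
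\end{thm}

\begin{proof}
Write $P=P_G(X,V)$ as in Lemma \ref{lem:Reduced}. Let $r=\dim E$ and $b=b(E)$, so that $b\le2g$ by \eqref{eq:bg}. Let $h$ be the genus of $X/G$ and $n$ the number of branch points. Unless we say otherwise, the cover that we use is $X\to X/G$.

If $r=1$, then $E$ is a character of order at least three, by the hypothesis on $P$. So $2h-2+n=b\le g$, and $3h+n\le\frac32(g+2)$. If $r\ge2$ and $h\ge1$, then $b\ge4h-4+n$ by \eqref{eq:Euler}, and $3h+n\le b+3$. We may therefore assume $r\ge2$ and $h=0$, as in Section \ref{sec:Count}. Set $N=N(G,E)$.

\smallskip
\emph{Case 1: $N<N_0$.} By Proposition \ref{prop:Gap}, $\rho_E(\sigma_i)\ge\max(1,c_0r)$ for all $i$. So \eqref{eq:Budget} gives $n\le b+2/c_0$.

In the remaining cases, fix an alternating component $L$ of degree $N\ge N_0$.

\smallskip
\emph{Case 2: $L$ is not standard.} Corollary \ref{cor:Nonstandard} gives $n\le b+C_2$.

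From now on $L$ is standard, and we use the notation of Section \ref{sec:Standard}. Since $E^{H_0}\neq0$, the variety $P$ is also an isogeny factor of $\Jac(X/H_0)$.

\smallskip
\emph{Case 3: $u=1$.} Let $m$ be the number of $\sigma_i$ on which the character $U$ is nontrivial. If $m\ge4$, then part (\ref{it:Trans1}) of Lemma \ref{lem:Transfer} gives
\[
b+2(N-1)=\sum_i\rho_E(\sigma_i)\ge n+4(N/2-2),
\]
so $n\le b+6$. Suppose $m\le3$.

If $U$ has order one or two, then $E=V\otimes\C$, and $m$ is $0$ or $2$ respectively. Thus $P_G(X,U)=0$. Since $\Ind_H^G(U|_H)=V\oplus U$ over $\Q$, formula \eqref{eq:Frobenius} gives $P=P_H(X,U)$. This is the Jacobian of $X/H$ or the Prym variety of the double cover $X/H_0\to X/H$, contrary to our hypothesis.

So $U$ has order at least three. Then $\Hom_L(W,\bar E)=\bar U\not\cong U$, so the character of $E$ is not real and $b\le g$. Part (\ref{it:Trans2}) of Lemma \ref{lem:Transfer} gives $2h'+n'=b+m\le g+3$. The cover $X/H_0\to X/H$ therefore satisfies $3h'+n'\le\frac32(g+3)$.

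\smallskip
\emph{Case 4: $u\ge2$.} We may assume $n>b$. If $N(G_U,U)\ge N_0$, then $u\ge N_0-1\ge C_3$, and Proposition \ref{prop:Two} gives $n\le b+C_3$.

If $N(G_U,U)<N_0$, then Proposition \ref{prop:Gap} gives $f_U(\tau_j)\ge\alpha$ for all $j$, where $\alpha=\max(1/u,c_0)\le1/2$. By part (\ref{it:Trans3}) of Lemma \ref{lem:Transfer}, the cover $X/H_0\to X/H$ satisfies
\[
3h'+n'\le\frac{2h'+\alpha n'}{\alpha}\le\frac{b/u+9}{\alpha}\le b+\frac9{c_0}.
\]

In every case the required bound holds with $C=\max(C_2,C_3,9/c_0)$.
\end{proof}

Combining Theorem \ref{thm:Precise} with Lemma \ref{lem:Moduli} proves Theorem \ref{thm:Main}.

\begin{rem}
For solvable groups the argument gives the exact threshold, and it does not use the classification. The reduction in Lemma \ref{lem:Reduced} passes only to subgroups and quotients, so it can be carried out within solvable groups. There are then no components, and Step 1 of Proposition \ref{prop:Gap} gives $f(\sigma)\ge1/4$ for all $\sigma\ne1$. For a cover of $\P^1$ it follows that $n\le b+8$, so $\mu(P)\le2g+5$. For $h\ge1$, formula \eqref{eq:Euler} gives $\mu(P)\le3g$. Both numbers are smaller than $g(g+1)/2$ when $g\ge6$. Together with Wirtinger's theorem, this shows that $\A_g$ is uniformized by generalized Prym varieties of solvable covers if and only if $g\le5$.

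For arbitrary groups we do not know whether part (2) of Corollary \ref{cor:Main} holds for all $g\ge7$. The reflection representation of the Weyl group of $E_8$ comes close to being a counterexample. Covers of $\P^1$ whose local monodromies are $2g+16$ reflections give $g$-dimensional Prym varieties depending on $2g+13$ parameters. For $g=7$ this is $27$, while $\dim\A_7=28$.
\end{rem}

\begin{thebibliography}{CLRR09}

\bibitem[ADF+20]{ADFIO2020}
Valery Alexeev, Ron Donagi, Gavril Farkas, Elham Izadi, and Angela Ortega, \emph{The uniformization of the moduli space of principally polarized abelian 6-folds}, J. Reine Angew. Math. \textbf{761} (2020), 163--217.

\bibitem[Asc00]{Aschbacher2000}
Michael Aschbacher, \emph{Finite group theory}, second ed., Cambridge University Press, 2000.

\bibitem[Bea77]{Beauville1977}
Arnaud Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. \textbf{41} (1977), 149--196.

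\bibitem[BL04]{BirkenhakeLange2004}
Christina Birkenhake and Herbert Lange, \emph{Complex abelian varieties}, second ed., Springer, 2004.

\bibitem[CLRR09]{CLRR2009}
Angel Carocca, Herbert Lange, Rub\'i E. Rodr\'iguez, and Anita M. Rojas, \emph{Prym--Tyurin varieties via Hecke algebras}, J. Reine Angew. Math. \textbf{634} (2009), 209--234.

\bibitem[dGFS]{dGFS}
Olivier de Gaay Fortman and Stefan Schreieder, \emph{Abelian varieties with no power isogenous to a Jacobian}, arXiv preprint (2024).

\bibitem[Don93]{Donagi1993}
Ron Donagi, \emph{Decomposition of spectral covers}, Ast\'erisque \textbf{218} (1993), 145--175.

\bibitem[FS82]{FriedmanSmith1982}
Robert Friedman and Roy Smith, \emph{The generic Torelli theorem for the Prym map}, Invent. Math. \textbf{67} (1982), 473--490.

\bibitem[Glu93]{Gluck1993}
David Gluck, \emph{Character value estimates for non-semisimple elements}, J. Algebra \textbf{155} (1993), 221--237.

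\bibitem[Gor91]{Gordeev1991}
Nikolai L. Gordeev, \emph{Coranks of elements of linear groups and the complexity of algebras of invariants}, Leningrad Math. J. \textbf{2} (1991), 245--267.

\bibitem[GS07]{GuralnickShareshian2007}
Robert M. Guralnick and John Shareshian, \emph{Symmetric and alternating groups as monodromy groups of Riemann surfaces I: generic covers and covers with many branch points}, Mem. Amer. Math. Soc. \textbf{189} (2007), no.~886.

\bibitem[GT90]{GuralnickThompson1990}
Robert M. Guralnick and John G. Thompson, \emph{Finite groups of genus zero}, J. Algebra \textbf{131} (1990), 303--341.

\bibitem[GT12]{GuralnickTiep2012}
Robert M. Guralnick and Pham Huu Tiep, \emph{A problem of Koll\'ar and Larsen on finite linear groups and crepant resolutions}, J. Eur. Math. Soc. \textbf{14} (2012), 605--657.

\bibitem[Kan95]{Kanev1995}
Vassil Kanev, \emph{Spectral curves and Prym--Tjurin varieties I}, Abelian varieties (Egloffstein, 1993), de Gruyter, 1995, 151--198.

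\bibitem[LR04]{LangeRecillas2004}
Herbert Lange and Sev\'in Recillas, \emph{Abelian varieties with group action}, J. Reine Angew. Math. \textbf{575} (2004), 135--155.

\bibitem[MSP07]{MSP2007}
Thomas W. M\"uller and Jan-Christoph Schlage-Puchta, \emph{Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks}, Adv. Math. \textbf{213} (2007), 919--982.

\bibitem[Ras77]{Rasala1977}
Richard Rasala, \emph{On the minimal degrees of characters of $S_n$}, J. Algebra \textbf{45} (1977), 132--181.

\bibitem[Sch88]{Schoen1988}
Chad Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}, Compositio Math. \textbf{65} (1988), 3--32.

\end{thebibliography}
\end{document}
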